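\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,textwidth=14cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\fin}{\hfill$\square$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title{On the rigidity of the initial singularity of de Sitter spacetimes,
and Thurston's bending conjecture in every dimension}
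\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Résumé}
Une variété hyperbolique convexe cocompacte de volume infini est duale d'un espace-temps de Sitter, dont la singularité initiale décrit le plissage du bord du c\oe ur convexe. Lorsque ce c\oe ur est d'intérieur non vide, on montre qu'en toute dimension la singularité, vue comme espace métrique muni d'une action de groupe, détermine l'espace-temps et la variété.

\vskip 0.5\baselineskip
\noindent{\bf Abstract}
A convex cocompact hyperbolic manifold of infinite volume is dual to a de Sitter spacetime, whose initial singularity records the bending of the boundary of the convex core. Assume that the core has non-empty interior. We prove that the singularity, as a metric space with a group action, determines the spacetime and the manifold. In dimension three this is Thurston's bending conjecture, proved by Dular and Schlenker. Our proof works in every dimension and uses no deformation theory.

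\section{Introduction}

A de Sitter spacetime is a time-oriented Lorentzian manifold modelled on the quadric $\dS$ of unit spacelike vectors of $\R^{1,n+1}$. We write $MGHC$ for maximal globally hyperbolic with a compact Cauchy hypersurface. Following Mess \cite{Mess}, Scannell \cite{Scannell} described the $MGHC$ de Sitter spacetimes in terms of closed conformally flat manifolds.

Kleinian groups give a large family of examples. Let $n\geq 2$, let $\Gamma$ be a torsion-free group, and let $\rho:\Gamma\to\mathrm{Isom}(\HH^{n+1})$ be discrete, faithful and convex cocompact. Let $\Lambda\subset\Sp^n$ be its limit set and $C$ the convex hull of $\Lambda$. We call $\rho$ \emph{non-degenerate} if $\Lambda\neq\Sp^n$ and $C$ has non-empty interior. The points of $\dS$ are the half-spaces of $\HH^{n+1}$, and those whose closure misses $\Lambda$ form an open set $\cD$. The \emph{dual spacetime} $M(\rho)=\cD/\Gamma$ has one $MGHC$ component for each end of $\HH^{n+1}/\Gamma$.

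The level $S_a\subset\cD$ of the cosmological time consists of the half-spaces at distance $a$ from $C$. As $a\to0$ these levels collapse onto the set $\Sigma$ of support hyperplanes of $C$. Their distances converge to a distance $d_\Sigma$, infinite between different components. It is the infimum of the total angle through which a hyperplane turns when it rolls on $C$ from one position to another. The space $(\Sigma,d_\Sigma)$, with its action of $\Gamma$, is the \emph{initial singularity}.

Such metric singularities were studied by Benedetti and Guadagnini \cite{BG} and by Bonsante \cite{Bonsante}. Belraouti showed that they are the common limit of the levels of all quasi-concave time functions. He did this first for flat spacetimes of dimension $2+1$ \cite{Bel1}, then for flat spacetimes of any dimension and for de Sitter and anti-de Sitter spacetimes of dimension $2+1$ \cite{Bel2}. Here we consider the inverse problem: can the spacetime be recovered from this limit?

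For $n=2$ the singularity is dual to the bending lamination of the convex core, and the problem is Thurston's bending conjecture. It was solved by Bonahon and Otal for rational laminations \cite{BO} and by Dular and Schlenker in general \cite{DS1}. Dular then allowed cusps \cite{Dular}, Prosanov, Schlenker and Smith treated the anti-de Sitter case \cite{PSS}, and Dular and Schlenker settled the companion conjecture on induced metrics \cite{DS2}. These works rest on the deformation theory of $3$-manifolds. For $n\geq3$ the deformation spaces can be singular \cite{JM}, and $\Sigma$ need not be one-dimensional. The local rigidity of strictly convex hypersurfaces does not apply either, since $\partial C$ contains a line through each of its points. The only general case we know to be settled for $n\geq 3$ is that of totally geodesic boundary, where $\Sigma$ is discrete (see \cite{BKM}). We prove the following.

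\begin{theo}\label{main}
Let $n\geq2$, and let $\rho_1,\rho_2:\Gamma\to\mathrm{Isom}(\HH^{n+1})$ be non-degenerate convex cocompact representations. If the initial singularities of $M(\rho_1)$ and $M(\rho_2)$ are $\Gamma$-equivariantly isometric, then $\rho_1$ and $\rho_2$ are conjugate. In particular the two spacetimes are isometric, and so are the two hyperbolic manifolds.
\end{theo}

All the components of the singularity are used. Non-degeneracy cannot be dropped: for every cocompact Fuchsian group acting on $\HH^3$, the singularity is a pair of points.

A point of the common singularity defines a round ball in each of two copies of $\R^n$. By matching the centres of suitable smaller balls, we build a correspondence between the two copies. At almost every point it is infinitesimally $1$-Lipschitz in one direction or in the other. Its coincidence points with a suitably oriented isometry then have index $+1$, and the theorem follows by counting them.

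The idea of deducing rigidity from the positivity of a fixed point index comes from circle packings (He and Schramm \cite{HS}, and Mishchenko \cite{Mish} for overlapping discs). An index count also gives the infinitesimal rigidity in \cite{PSS}. Combining two isometric convex hypersurfaces into a third convex object goes back to Pogorelov \cite{Pog}.

\section{Initial singularity and horizon}

Put $V=\R^{1,n+1}$ and $Q(q)=\langle q,q\rangle$. We identify $\Sp^n$ with the future null vectors of first coordinate $1$, and $q\in V$ with the function $q(\xi)=\langle q,\xi\rangle$ on $\Sp^n$. Then $Q(q)=-(\max q)(\min q)$, and $q\leq0$ exactly when $q$ is future causal or zero. A point $N\in\dS$ defines the open round ball $B(N)=\{N>0\}$, and $B(N)\subset B(N')$ exactly when $N\leq N'$. A curve $(q_u)$ in $V$ is \emph{concave} if every function $u\mapsto q_u(\xi)$ is concave.

Let $\rho$ be non-degenerate, so that $\Lambda$ spans $V$, and let $C^*=\{q: q\leq0\text{ on }\Lambda\}$. We shall use two consequences of the fact that $\Lambda$ spans.
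\begin{itemize}
\item The elements of $C^*$ lying above some element of a given bounded set form a bounded set.
\item A vector $q\in C^*$ with $Q(q)\leq 0$ satisfies $q\leq0$. So if $N,N'\in C^*\cap\dS$ and $\langle N,N'\rangle\leq-1$, then $N+N'\leq0$.
\end{itemize}

The \emph{horizon} is $\cH=\{N\in\dS:\max_\Lambda N=0\}$. The zeros of $N\in\cH$ on $\Lambda$ are its \emph{contact points}. The set $\Sigma$ consists of the $N\in\cH$ with at least two contact points, and the \emph{face} $C\cap N^\perp$ is their convex hull. The balls of the elements of $\Sigma$ cover $\Sp^n\setminus\Lambda$, as one sees by growing a horoball until it touches $C$.

If $N\leq N'$ in $\cH$ and $\xi$ is a contact point of $N$, then $N'-N\in\R\xi$. Hence every $N\in\cH$ lies below a unique \emph{maximal} element of $\cH$, and the elements of $\Sigma$ are maximal.

The level $S_a$ is the set of points $\cosh(a)\sigma+\sinh(a)x$, with $\sigma\in\Sigma$ and $x$ in its face. It is a cocompact $C^1$ spacelike hypersurface. Since $\langle d\sigma,dx\rangle\geq0$ by convexity, its distance $d_a$ decreases as $a$ decreases. The limit as $a\to0$ does not depend on the points $x$, and it is $d_\Sigma$ by definition.

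Given $t,t'>0$ and $\theta\in[0,\pi]$, consider the segment of the Euclidean plane between the points with polar coordinates $(t,0)$ and $(t',\theta)$. We denote its length by $D$. For $\theta<\pi$ we parametrize it at constant speed as $(t_u,\theta_u)$, $u\in[0,1]$.

\begin{lemm}\label{levels}
The level $S_a$ is $\mathrm{CAT}(1)$, and $\langle N,N'\rangle\leq\cos\min(d_a(N,N'),\pi)$ on $S_a$. If $N(\cdot)$ is a unit speed geodesic of length $\theta<\pi$, then $q_u=t_uN(\theta_u)$ is concave and $Q(\dot q_u)=D^2$ almost everywhere.
\end{lemm}

\begin{proof}
For a compact convex body $K\subset\HH^{n+1}$, let $K^\vee\subset\dS$ be the set of outer unit normals of its support hyperplanes, with the length metric. If $K$ is a polytope, then $K^\vee$ is $\mathrm{CAT}(1)$. This is due to Rivin and Hodgson \cite{RH} for $n=2$ and to Charney and Davis \cite{CD} in general.

Suppose that $K$ is smooth with positive definite second fundamental form. A unit speed geodesic of $K^\vee$ satisfies $\ddot N+N=kx$ with $k>0$ and $x\in\partial K$. Hence $\ddot q=t_u\dot\theta_u^2\,kx\leq0$, and $Q(\dot q)=D^2$. Moreover $g=\langle N(0),N(\cdot)\rangle$ satisfies $\ddot g+g\leq0$, so $g\leq\cos$ on $[0,\pi]$.

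It remains to see that $\langle N,N'\rangle>-1$ forces the distance to be less than $\pi$. In that case $B(N)$ and $B(N')$ share a point $\zeta$. The set $\{N''\in K^\vee:N''(\zeta)>0\}$ corresponds to the part of $\partial K$ visible from $\zeta$, so it is connected. On it $N+N''$ is positive at $\zeta$ and pairs negatively with the interior of $K$. So $N+N''$ is spacelike, $\langle N,N''\rangle>-1$, and the distance to $N$ never takes the value $\pi$.

Finally, $S_a$ coincides on any given compact subset with $K^\vee$, where $K$ is the $a$-neighbourhood of the intersection of $C$ with a large ball. This body is strictly convex. So if $K_j\to K$, the $K_j^\vee$ and their tangent hyperplanes converge uniformly, and their distances converge. Approximating by polytopes and by smooth bodies gives the lemma, since the derivatives of a convergent sequence of concave functions converge almost everywhere.
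\end{proof}

The next statement is a de Sitter counterpart of results of \cite{Bel2} on flat horizons. Let $\overline\Sigma$ be the metric completion of $\Sigma$ for $d=\min(d_\Sigma,\pi)$.

\begin{prop}\label{horizon}
The function $d$ extends to a pseudo-distance on $\cH$ with the following properties.
\begin{enumerate}
\item $\langle N,N'\rangle\leq\cos d(N,N')$.
\item If $\xi$ is a contact point of $N$, there are $\sigma_k\in\Sigma$ and points $x_k$ in their faces such that $d(\sigma_k,N)\to0$ and $x_k\to\xi$. So $N$ has a \emph{class} in $\overline\Sigma$, which depends continuously on $N$ by 1.
\item Let $N,N'$ be maximal with $\theta=d(N,N')<\pi$, and let $t,t'>0$. There is a continuous concave curve $q_u=t_uN_u$ from $tN$ to $t'N'$, with $N_u\in\cH$ and $Q(\dot q_u)=D^2$ almost everywhere. The class of $N_u$ is the only point of $\overline\Sigma$ at distance $\theta_u$ from $N$ and $\theta-\theta_u$ from $N'$.
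\end{enumerate}
\end{prop}

\begin{proof}
Every $N\in\cH$ is a limit of points $N^a\in S_a$: add a small future timelike vector and normalize. Define $d(N,N')$ as the limit of $\min(d_a(N^a,N'^a),\pi)$ along a fixed ultrafilter converging to $a=0$. By Lemma~\ref{levels} it does not depend on the approximating points, and 1 holds.

For 2, let $y_k\to\xi$ along a geodesic ray of the hyperplane $N^\perp$. Since $C$ contains a ray to $\xi$, we have $\dist(y_k,C)\to0$. Let $x_k$ be the projection to $C$ of $\cosh(1)y_k+\sinh(1)N$, and let $\sigma_k$ be the corresponding normal at $x_k$. As $C$ lies on the other side of $N^\perp$, we get $\dist(x_k,y_k)\to0$ and $\langle N,\sigma_k\rangle\to1$.

For 3, take the limit of the curves of Lemma~\ref{levels}. They lie in $C^*$ and above their chords, so they are bounded. The limit is concave, has the required speed, and satisfies $q_u/t_u\in\cH$. Concavity gives $q_{0+}\geq q_0$, and maximality gives equality; the same holds at $u=1$. The last assertion is the limit of the $\mathrm{CAT}(1)$ inequality.
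\end{proof}

\begin{lemm}\label{usc}
Let $N\in\cH$ be maximal, and let $N_k\in\cH$ satisfy $d(N_k,N)\to0$. Then $N_k\leq N+o(1)$ uniformly on $\Sp^n$. In particular a class contains at most one maximal element.
\end{lemm}

\begin{proof}
We may assume that the $N_k$ are maximal. Suppose that $N_k(\eta_k)\geq N(\eta_k)+2\delta$, with $\delta>0$ and $\eta_k\to\eta$. Let $q_u$ be the curve from $N$ to $N_k$ with $t=t'=1$, of length $D_k\to0$. Choose $u_k$ with $q_{u_k}(\eta_k)=N(\eta_k)+\delta$. By concavity $\dot q_u(\eta_k)\geq\delta$ for $u<u_k$, so
$$\min\dot q_u=-D_k^2/\max\dot q_u\geq-D_k^2/\delta .$$
Thus $q_{u_k}\geq N-D_k^2/\delta$. A subsequence converges to some $N'\in\cH$ with $N'\geq N$ and $N'(\eta)=N(\eta)+\delta$. This contradicts maximality.
\end{proof}

A \emph{subspace} of $C$ will mean a complete totally geodesic subspace of $\HH^{n+1}$, of dimension at least two, contained in $C$. We need the convex cocompact case of a theorem of Lee and Oh on manifolds of infinite volume.

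\begin{prop}{\em \cite{LO}.}\label{leeoh}
The maximal subspaces of $C$ form finitely many $\Gamma$-orbits, and each has a cocompact stabilizer. In particular they form a locally finite family.\fin
\end{prop}

\section{Spacetimes with the same singularity}

From now on $\rho_1$ and $\rho_2$ satisfy the hypotheses of Theorem~\ref{main}, and their objects carry an index $i\in\{1,2\}$. We use the given isometry to identify the two singularities and their completions. Let $\Sigma^\sharp\subset\overline\Sigma$ be the set of classes that occur in both horizons; it contains $\Sigma$. For $\sigma\in\Sigma^\sharp$, let $N_i(\sigma)\in\cH_i$ be the maximal element of class $\sigma$.

Given $(\sigma,t)$ and $(\sigma',t')$ with $d(\sigma,\sigma')<\pi$, Proposition~\ref{horizon} gives two curves $q_{1,u}$ and $q_{2,u}$. They have the same $t_u$, the same length $D$, and the same class $\sigma_u\in\Sigma^\sharp$ at each time. We call them the \emph{two geodesics} from $(\sigma,t)$ to $(\sigma',t')$.

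We use three classical facts. The sets $\Lambda_i$ have Lebesgue measure zero \cite{Tukia1}. There is an equivariant quasisymmetric homeomorphism $f:\Lambda_1\to\Lambda_2$, which extends the correspondence between orbits continuously \cite{Tukia2}. If the translation lengths $\ell_1$ and $\ell_2$ agree on $\Gamma$, then $f$ preserves cross-ratios and the representations are conjugate \cite{Kim}.

\begin{lemm}\label{contact}
For $\sigma\in\Sigma^\sharp$, the map $f$ sends the contact points of $N_1(\sigma)$ onto those of $N_2(\sigma)$.
\end{lemm}

\begin{proof}
Let $\xi$ be a contact point of $N_1(\sigma)$, and take $\sigma_k,x_k$ as in Proposition~\ref{horizon}. Choose $\gamma_k\in\Gamma$ with $\rho_1(\gamma_k)^{-1}x_k$ bounded. Along a subsequence, $N_1(\gamma_k^{-1}\sigma_k)$ converges to $N_1(\sigma_*)$ for some $\sigma_*\in\Sigma$. Hence $d(\gamma_k\sigma_*,\sigma)\to0$.

Let $y$ be in the face of $N_2(\sigma_*)$. Then $\rho_2(\gamma_k)y$ tends to $f(\xi)$ and lies in the convex hull of the contact points of $N_2(\gamma_k\sigma_*)$. So some of these contact points tend to $f(\xi)$. Lemma~\ref{usc} gives $N_2(\sigma)(f(\xi))\geq0$, so $f(\xi)$ is a contact point. The converse is symmetric.
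\end{proof}

\begin{lemm}\label{axis}
If $\rho_1$ and $\rho_2$ are not conjugate, there is $\gamma\in\Gamma$ with $\ell_1(\gamma)\neq\ell_2(\gamma)$ such that no element of $\cH_i$ vanishes at a fixed point of $\rho_i(\gamma)$, for $i=1,2$.
\end{lemm}

\begin{proof}
We first find a geodesic line in the interior of $C_1$. Choose a geodesic $(\eta,\xi)$ of $C_1$ whose forward orbit is dense in the non-wandering set of the geodesic flow. Let $E$ be the image, in the Euclidean space $\xi^\perp/\R\xi$, of the elements of $\cH_1$ that vanish at $\xi$. Given $\eta'\in\Lambda_1\setminus\{\xi\}$, let $E'\subset E$ be the image of those that also vanish at $\eta'$. It is compact.

By density, some $\gamma_k$ bring points of $(\eta,\xi)$ tending to $\xi$ into a compact set, with $\gamma_k(\eta,\xi)\to(\eta',\xi)$. The vectors $\rho_1(\gamma_k)\xi$ tend to $0$. In the limit we get a linear isometry of $\xi^\perp/\R\xi$ which sends $E$ into $E'$. By compactness it sends $E'$ onto $E'$, so $E=E'$. A maximal element vanishing at $\xi$ would therefore vanish at every $\eta'$, which is impossible. So $E$ is empty and $(\eta,\xi)$ lies in the interior of $C_1$.

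Take $\gamma_0$ with $\ell_1(\gamma_0)\neq\ell_2(\gamma_0)$ and with fixed points $\gamma_0^\pm$. By minimality of $\Lambda_1$, choose $g,g'\in\Gamma$ with $g\gamma_0^+$ close to $\xi$ and $g'\gamma_0^-$ close to $\eta$. For $m$ large, the axis of $\gamma=g\gamma_0^mg'^{-1}$ lies in the interior of $C_1$, and $\ell_i(\gamma)=m\ell_i(\gamma_0)+O(1)$. By Lemma~\ref{contact} its axis in $C_2$ lies in no support hyperplane either. Being periodic, both axes stay at a positive distance from $\partial C_i$. So they are not asymptotic to any hyperplane $N^\perp$ with $N\in\cH_i$.
\end{proof}

\emph{For the rest of the paper we assume that $\rho_1$ and $\rho_2$ are not conjugate.} Take $\gamma$ as in Lemma~\ref{axis}. Up to exchanging the indices, $\kappa=\ell_2(\gamma)/\ell_1(\gamma)<1$. For each $i$ choose a chart $\Sp^n=\R^n\cup\{\infty\}$ in which $\rho_i(\gamma)$ repels from $0$ and attracts to $\infty$. Then
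\begin{equation}\label{growth}
|f(\xi)|\asymp|\xi|^\kappa,\qquad\text{and}\qquad |z|\asymp|\xi|\ \text{ for } z\in \overline{B(N)}
\end{equation}
whenever $\xi$ is a contact point of $N\in\cH_i$. Indeed, by $\gamma$-invariance we may assume $1\leq|\xi|\leq e^{\ell_i(\gamma)}$. If the second estimate failed, a limit of such balls would give an element of $\cH_i$ vanishing at $0$ or at $\infty$.

In these charts $V$ is the space of polynomials $q(z)=\alpha+v\cdot z-\beta(q)|z|^2/2$. The point $y\in\R^n$ corresponds to the null vector $e_y=-|\cdot-y|^2/2$, and
$$\langle q,e_y\rangle=q(y),\qquad Q(q)=|\nabla q(y)|^2+2q(y)\beta(q).$$
The coefficient $\beta$ is convex along concave curves. The ball of centre $c$ and radius $R$ is $N=(R^2-|\cdot-c|^2)/2R$, and the metric of $\dS$ is $(|dc|^2-dR^2)/R^2$. We write $c_i(\sigma)$ and $R_i(\sigma)$ for the centre and radius of $N_i(\sigma)$.

We now combine the balls of one structure with the radii of the other. Put
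$$\cA_1=\{q\in V:\ q\leq tN_1(\sigma)\text{ for some }\sigma\in\Sigma^\sharp\text{ and }0\leq t\leq R_2(\sigma)\},$$
and define $\cA_2$ symmetrically. For $q\in\cA_i$ let
$$Z_i(q)=\{\zeta\in\R^n:\ q'(\zeta)\leq q(\zeta)\text{ for all }q'\in\cA_i\}.$$
Let $q=tN_i(\sigma)\in\cA_i$ with $t>0$. Then $Z_i(q)$ is a compact subset of $\overline{B(N_i(\sigma))}$ which contains the contact points. At its other points $q>0$, because the balls of $\Sigma$ cover the complement of $\Lambda_i$.

\begin{lemm}\label{convex}
The sets $\cA_i$ are closed and convex.
\end{lemm}

\begin{proof}
Consider $tN_1(\sigma)$ and $t'N_1(\sigma')$ with $0<t\leq R_2(\sigma)$ and $0<t'\leq R_2(\sigma')$. If $d(\sigma,\sigma')=\pi$, then $N_1(\sigma)+N_1(\sigma')\leq0$, and any convex combination lies below a smaller multiple of one of the two. Otherwise take the two geodesics. By convexity $\beta(q_{2,u})\leq1$, so $t_u\leq R_2(\sigma_u)$. Hence $q_{1,u}$ belongs to $\cA_1$, and so does its chord.

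Now suppose $q_k\to q$ with $q_k\leq t_kN_1(\sigma_k)$ and $t_k\leq R_2(\sigma_k)$. After extraction $t_kN_1(\sigma_k)$ converges in $C_1^*$, and $t_k\to t$. If $t=0$ then $q\leq0$. If $t>0$ then $N_1(\sigma_k)$ converges. By Lemma~\ref{contact} and \eqref{growth} the balls of the $N_2(\sigma_k)$ are bounded, with radii at least $t_k$, so they also converge after extraction. The two limits have the same class $\sigma$, and $q\leq tN_1(\sigma)$ with $t\leq R_2(\sigma)$.
\end{proof}

\begin{lemm}\label{acyclic}
For $q=R_2(\sigma)N_1(\sigma)$, the set $Z_1(q)$ has the \v{C}ech cohomology of a point. The same holds with the indices exchanged.
\end{lemm}

\begin{proof}
By Alexander duality it suffices to contract $U=\Sp^n\setminus Z_1(q)$. We regard the elements of $V$ as functions on $\Sp^n$ again. Let $\mathcal W$ be the set of $q'\in\cA_1$ such that $q'-q$ is positive somewhere. For $q'\in\mathcal W$, the set $\{q'>q\}$ is a proper spherical cap contained in $U$. Its centre $m(q')$ depends continuously on $q'$.

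A partition of unity gives a continuous map $\zeta\mapsto q_\zeta$ from $U$ to the interior of $\cA_1$, with $q_\zeta(\zeta)>q(\zeta)$. Moving inside the caps, the identity of $U$ is homotopic to $\zeta\mapsto m(q_\zeta)$. So it suffices to contract $\zeta\mapsto q_\zeta$ in $\mathcal W$.

We use the retraction of \cite{Bonsante}. For $q'$ in the interior of $\cA_1$, let $r(q')$ be the point of $\cA_1$ above $q'$ at maximal Lorentzian distance from $q'$. It exists by compactness and is unique by the reverse triangle inequality. It is continuous in $q'$, because the maximal distance is concave and hence continuous. It is a maximal element of $\cA_1$, so it has the form $t'N_1(\sigma')$ with $0\leq t'\leq R_2(\sigma')$.

Move $q_\zeta$ linearly to $r(q_\zeta)$, then linearly to $0$. The first move stays in $\mathcal W$. Suppose that $\lambda t'N_1(\sigma')\leq q$ with $0\leq\lambda<1$. Since $q$ changes sign, $\lambda t'>0$. So the two balls are nested, and $\sigma'=\sigma$ by maximality. The inequality now forces $\lambda t'=R_2(\sigma)$, which is impossible. So the second move also stays in $\mathcal W$.
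\end{proof}

\section{Correspondence of centres}

Let $\sigma\in\Sigma^\sharp$ and $0<t\leq\min(R_1(\sigma),R_2(\sigma))$. For $i=1,2$ put $q_i=tN_i(\sigma)$, choose $\zeta_i\in Z_i(q_i)$, and set
$$s_i=1-t/R_i(\sigma),\qquad P_i=q_i+s_ie_{\zeta_i},\qquad p_i=(1-s_i)c_i(\sigma)+s_i\zeta_i .$$
Then $\beta(P_i)=1$, and $p_i$ is the centre of the ball $\{P_i>0\}\subset B(N_i(\sigma))$. The choice of $\zeta_i$ is irrelevant when $s_i=0$.

\begin{defi}
We call $(\sigma,t,\zeta_1,\zeta_2)$ a \emph{configuration} in each of the following cases:
\begin{itemize}
\item type $0$: $\zeta_1\in\Lambda_1$ and $\zeta_2=f(\zeta_1)$;
\item type $1$: $s_2=0$, $s_1>0$ and $\zeta_1\notin\Lambda_1$;
\item type $2$: $s_1=0$, $s_2>0$ and $\zeta_2\notin\Lambda_2$.
\end{itemize}
The correspondence $\cK\subset\R^n\times\R^n$ consists of the graph of $f$ and of the points $(p_1,p_2)$ of all configurations. Its two projections are denoted by $\pi_1$ and $\pi_2$.
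\end{defi}

A configuration of type $0$ amounts to two balls $P_i/t\in\cH_i$ with the same class and the same radius $t$, together with contact points $\xi$ and $f(\xi)$.

Given two configurations, we mark the data of the second with a prime and write $\Delta$ for differences. We let $D$ be the length associated with $t$, $t'$ and $d(\sigma,\sigma')$. Expanding $Q(P_i-P_i')$ gives
\begin{equation}\label{lower}
|\Delta p_i|^2=Q(\Delta q_i)+2s_i(q_i-q_i')(\zeta_i)+2s_i'(q_i'-q_i)(\zeta_i')+s_is_i'|\Delta\zeta_i|^2 .
\end{equation}
The first term is at least $D^2$ by Proposition~\ref{horizon}, and the other three are non-negative.

For $p\in\R^n$, let $h_i(p)$ be the largest number such that
$$P_{i,p}=\tfrac12\big(h_i(p)-|\cdot-p|^2\big)\in\cA_i .$$
By Lemma~\ref{convex}, $h_i(p)-|p|^2$ is concave. We have $0\leq h_i\leq\dist(\cdot,\Lambda_i)^2$. Comparison with $tN_i(\sigma)$, for $t$ small and $p\in B(N_i(\sigma))$, shows that $h_i>0$ off $\Lambda_i$. Let $\cO_i$ be the open set $\{h_i<\dist(\cdot,\Lambda_i)^2\}$.

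In any configuration $P_i=P_{i,p_i}$, because $P_i(\zeta_i)=q_i(\zeta_i)$. The function $P_i$ has no zero on $\Lambda_i$ exactly when the type is $i$. So the points of type $i$ form the open subset $\pi_i^{-1}(\cO_i)$ of $\cK$.

\begin{lemm}\label{onto}
Let $p\notin\Lambda_1$, and suppose that $P_{1,p}\leq tN_1(\sigma)$ with $0\leq t\leq R_2(\sigma)$. Then $(\sigma,t)$ is part of a configuration with $p_1=p$.
\end{lemm}

\begin{proof}
We have $t>0$ because $h_1(p)>0$. Put $q=tN_1(\sigma)$. The polynomial $q-P_{1,p}$ has infimum $0$, so it equals $-se_\zeta$ with $s=1-t/R_1(\sigma)\geq0$. If $s=0$, any contact point gives a configuration of type $0$.

Let $s>0$, and let $\langle x,\cdot\rangle$ be a non-zero linear form whose maximum on $\cA_1$ is attained at the boundary point $P_{1,p}$. Since $\cA_1$ is stable under adding non-positive functions, $x$ is future causal. Hence $\langle x,q-P_{1,p}\rangle=0$, so $x$ is a positive multiple of $e_\zeta$. Thus $\zeta\in Z_1(q)$. If $\zeta\in\Lambda_1$ we get type $0$. Otherwise $q(\zeta)>0$, which forces $t=R_2(\sigma)$, and we get type $1$.
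\end{proof}

\begin{prop}\label{cycle}
The set $\cK$ is closed, and $|p_2|\asymp|p_1|^\kappa$ on $\cK$. The projections $\pi_i$ are proper and onto, and their fibres have the \v{C}ech cohomology of a point. At least one of the two fibres through any point of $\cK$ is a singleton.
\end{prop}

\begin{proof}
The estimate follows from \eqref{growth} and Lemma~\ref{contact}. It gives properness once $\cK$ is known to be closed. Surjectivity follows from Lemma~\ref{onto}.

The fibre of $\pi_1$ over $\xi\in\Lambda_1$ is $\{(\xi,f(\xi))\}$. By \eqref{lower}, two configurations with the same $p_1$ have the same $(\sigma,t)$, and the same $\zeta_1$ if $s_1>0$. So the fibre is a point unless $s_1=0<s_2$. In that case it is homeomorphic to $Z_2(R_1(\sigma)N_2(\sigma))$, to which Lemma~\ref{acyclic} applies, and the fibres of $\pi_2$ through its points are singletons.

It remains to show that a limit $(p_1,p_2)$ of points of $\cK$ lies in $\cK$. The graph of $f$ is closed. A limit of points of type $0$ is of type $0$, or lies on the graph if the radii tend to $0$. By symmetry we are left with configurations of type $1$, with data $\sigma_k$ and $t_k=R_2(\sigma_k)$. Their functions $P_1$, which we call $P^k$, converge to $P=P_{1,p_1}$. We pass to subsequences freely.

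Suppose that $p_1\in\cO_1$. As in the proof of Lemma~\ref{convex}, $t_k\to t>0$ and the $N_i(\sigma_k)$ converge to balls of a common class $\sigma$. The second ball has centre $p_2$ and radius $t$, and $P\leq tN_1(\sigma)$. The configuration given by Lemma~\ref{onto} has type $1$, so $t=R_2(\sigma)$. The second ball is therefore $N_2(\sigma)$, and $(p_1,p_2)\in\cK$.

Suppose now that $p_1\notin\cO_1$, and put $t=\dist(p_1,\Lambda_1)$, so that $Q(P)=t^2$. Each $P^k$ is a positive multiple of a point of $\cD_1$. Hence
$$P^k=t_k'N_1(\sigma_k')+a_kx_k,$$
with $t_k',a_k>0$, $\sigma_k'\in\Sigma$, and $x_k$ in the face of $N_1(\sigma_k')$. Let $\xi\in\Lambda_1$ be a zero of $P$. The vectors $t_kN_1(\sigma_k)$ and $t_k'N_1(\sigma_k')$ lie in $C_1^*$ above $P^k$, so they converge to points of $P+\R e_\xi$. It follows that $t_k\to t$, and that the length $D_k$ between $(\sigma_k,t_k)$ and $(\sigma_k',t_k')$ tends to $0$.

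We may choose $\xi$ to be a limit of contact points of the $N_1(\sigma_k')$. Indeed, if $a_kx_k\to0$, any such limit is a zero of $P$. Otherwise $a_kx_k$ tends to a non-zero multiple of $e_\xi$, so $x_k\to\xi$, and $x_k$ lies in the convex hull of these contact points.

The balls of $N_1(\sigma_k)$ and $N_1(\sigma_k')$ both contain $\{P^k>0\}$, so $d(\sigma_k,\sigma_k')<\pi$. Take the two geodesics from $(\sigma_k,t_k)$ to $(\sigma_k',t_k')$. By concavity $q_{1,u}\geq P^k-ua_kx_k$, and $-x_k$ has a positive infimum on $\R^n$. So $q_{1,u}\notin\cA_1$ for $u>0$, which forces $\beta(q_{2,u})>1=\beta(q_{2,0})$. Being convex, $\beta(q_{2,u})$ is therefore increasing.

The ball of $q_{2,u}$ has radius $R=t_u/\beta(q_{2,u})$; call its centre $c$. We obtain
$$\dot R\leq|\dot t_u|\leq D_k,\qquad |\dot c|^2-\dot R^2=R^2\dot\theta_u^2\leq D_k^2 ,$$
and so $|\dot c|+\dot R\leq3D_k$. Thus the ball of $N_2(\sigma_k')$ lies within $t_k+3D_k$ of $c_2(\sigma_k)$. By Lemma~\ref{contact}, $|f(\xi)-p_2|\leq t$ in the limit.

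If $t=0$, then $(p_1,p_2)=(\xi,f(\xi))$. If $t>0$, the balls of radius $t$ about $p_1$ and $p_2$ belong to the two horizons, have the class $\lim\sigma_k$, and have the contact points $\xi$ and $f(\xi)$. So $(p_1,p_2)$ is of type $0$.
\end{proof}

\section{Contracting points}

\begin{defi}
A point $z\in\cK$ is \emph{$1$-contracting} if $|\Delta p_2|\leq(1+o(1))|\Delta p_1|$ as $z'\to z$ in $\cK$. It is \emph{$2$-contracting} if the same holds with the indices exchanged. It is \emph{contracting} if it is one or the other.
\end{defi}

Let $\mu$ denote the $n$-dimensional Hausdorff measure. We shall prove that $\mu$-almost every point of $\cK$ is contracting. Call $p\notin\Lambda_i\cup\cO_i$ a \emph{flat point} for $\Lambda_i$ if it has a unique nearest point $\xi\in\Lambda_i$ and
$$h_i(p')=|p'-\xi|^2+o(|p'-p|^2).$$

\begin{prop}\label{contract}
Points of type $i\in\{1,2\}$ are $i$-contracting. A point of type $0$ is contracting if $p_1$ or $p_2$ is flat. Two configurations of type $0$ with $|\Delta p_1|<t$ satisfy
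\begin{equation}\label{lip}
|\Delta p_2|\leq2|\Delta p_1|+16|\Delta\zeta_2| .
\end{equation}
\end{prop}

\begin{proof}
Consider a configuration of type $0$ or $1$, and any other configuration with $|\Delta p_1|<t$. By \eqref{lower}, $D\leq|\Delta p_1|$, so $d(\sigma,\sigma')<\pi$ and the two geodesics exist. In type $0$ let $y=\zeta_2$. In type $1$ let $y$ be any contact point of $N_2(\sigma)$. Put $\delta=-P_2'(y)\geq0$ and
$$\alpha_u=q_{2,u}(y),\qquad v_u=\nabla q_{2,u}(y),\qquad\beta_u=\beta(q_{2,u}).$$
The function $\alpha$ is concave, non-positive, and zero at $u=0$. So it decreases to $\alpha_1=-\delta+s_2'|\zeta_2'-y|^2/2\leq0$. In particular $\Var\alpha\leq\delta$ and $s_2'|\zeta_2'-y|^2\leq2\delta$. We also have
$$|\dot v|^2=D^2-2\dot\alpha\dot\beta,\qquad v_0=p_2-y,\qquad v_1=p_2'-y+s_2'(y-\zeta_2').$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{upper}
|\Delta p_2|\leq|\Delta p_1|+\sqrt{2\delta\Var\beta}+\sqrt{2\delta s_2'}\leq|\Delta p_1|+4\sqrt\delta ,
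\end{equation}
since $\beta$ is convex with values in $(0,1]$.

In type $0$, if $p_2$ is flat then $\delta=o(|\Delta p_2|^2)$, so the point is $1$-contracting. If both configurations have type $0$, then
$$\delta\leq-P_2'(\zeta_2)-P_2(\zeta_2')=\Delta p_2\cdot\Delta\zeta_2,$$
and \eqref{lip} follows.

In type $1$, nearby points also have type $1$. So $s_2'=0$ and $\beta_0=\beta_1=1$, and $\delta\to0$ by continuity of $h_2$. The ball of $q_{2,u}$ has radius $t_u/\beta_u$, so $q_{1,u}/\beta_u\in\cA_1$. Put $\psi=q_1(\zeta_1)>0$. Using $\zeta_1\in Z_1(q_1)$, concavity and \eqref{lower} in turn, we get
$$\beta_u\psi\geq q_{1,u}(\zeta_1)\geq\psi-(q_1-q_1')(\zeta_1)\geq\psi-\frac{|\Delta p_1|^2}{2s_1} .$$
Hence $\Var\beta\leq|\Delta p_1|^2/(s_1\psi)$. The first inequality of \eqref{upper} now shows that the point is $1$-contracting. The remaining cases are symmetric.
\end{proof}

Non-flat points can have positive measure, for instance when $\partial C_i$ is bent along a subspace. We show that this is the only way it happens. For a maximal subspace $Y$ of $C_i$, let $F_Y\subset\Sigma$ be the set of support hyperplanes containing $Y$. It is a convex subset of the unit sphere of the Euclidean space $Y^\perp$. A \emph{ridge point} is the centre of a ball $N+se_\xi$, where $s>0$, $\xi\in\partial_\infty Y$, and $N$ is interior to $F_Y$ in this sphere.

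\begin{lemm}\label{dichotomy}
Lebesgue almost every point of $\R^n\setminus(\Lambda_i\cup\cO_i)$ is flat or is a ridge point.
\end{lemm}

\begin{proof}
We drop the index $i$. The concave functions $h(p)-|p|^2$ and $\dist(p,\Lambda)^2-|p|^2$ agree on the set considered. By Alexandrov's theorem, at almost every point $p$ of this set they have the same second order expansion, and
$$\xi(p')=\xi+A(p'-p)+o(|p'-p|)$$
for every choice of nearest points $\xi(p')\in\Lambda$. If $A=0$ then $p$ is flat. Suppose that $A$ has rank $k\geq1$ and image $T$.

Then $\Lambda$ contains a point $\xi+v+o(|v|)$ for each small $v\in T$. In the upper half-space let $x_r=(\xi,r)$, which lies in $C$ because $\infty\in\Lambda$. Let $\Pi$ be the vertical $(k+1)$-plane over $\xi+T$. If $r_j\to0$ and $\gamma_jx_{r_j}$ is bounded, every limit of $\gamma_j\Pi$ has its ideal boundary in $\Lambda$. So, as $r\to0$, the point $x_r$ is within $o(1)$ of a maximal subspace of dimension at least $k+1$.

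By Proposition~\ref{leeoh} and cocompactness, two maximal subspaces that come close enough must meet. So for small $r$ these subspaces lie in a single connected component $W$ of the union of all maximal subspaces. Let $E\subset V$ be the linear span of $W$, of dimension $m+2$. Then $m\geq k$ and $e_\xi\in E$.

Let $N\in\cH$ be the ball of centre $p$ through $\xi$, and write $N=N_E+N_0$ in $E\oplus E^\perp$. Choose $r_j\to0$ and $\gamma_j$ so that $\gamma_jx_{r_j}\to x$ and $\gamma_jW=W'$ is constant. Then $x\in W'$. Since $\langle N,x_r\rangle\to0$, we may assume that $\gamma_jN$ converges to a support hyperplane $N'$ at $x$. A support hyperplane that meets a subspace contains it. By connectedness, $N'$ is orthogonal to $W'$.

It follows that $\gamma_jN_E\to0$. So $Q(N_E)=0$, and since $N_E$ is orthogonal to $e_\xi$, we have $N_E=se_\xi$. It also follows that $\gamma_jN_0\to N'$. The $\gamma_j$ are Euclidean isometries from $E^\perp$ onto $W'^\perp$, and they preserve the closed set $C^*$. Hence $N_0\in C^*$. Thus $N=N_0+se_\xi$, where $N_0$ is a support hyperplane containing $W$, and $s\geq0$ because $N_0$ is maximal.

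There are countably many components $W$; fix one. The point $\xi$ lies on the round $m$-sphere defined by $E$, and the last formula shows that $p-\xi$ is normal to this sphere. So, off a null set, $\xi(p)$ is given by one of two smooth maps of rank $m$. Hence $k=m$ for almost every $p$ associated with $W$. In that case $W$ contains a subspace of dimension $m+1$, so $W$ is a single maximal subspace $Y$.

The centre $p$ depends smoothly on $(N_0,s,\xi)$, which varies in a manifold of dimension $(n-m-1)+1+m=n$. So the points with $s=0$ or $N_0\in\partial F_Y$ form a null set.
\end{proof}

\begin{lemm}\label{ridge}
Among the points of type $0$ such that $s_1,s_2>0$ and $p_1$ or $p_2$ is a ridge point, $\mu$-almost all are contracting.
\end{lemm}

\begin{proof}
Fix a maximal subspace $Y$ of $C_1$, of dimension $m+1$, such that $F_Y$ has non-empty interior. Let $\sigma,\sigma'\in F_Y$. By Lemma~\ref{contact}, $N_i(\sigma)$ and $N_i(\sigma')$ have two common contact points $y,y'$. If $d(\sigma,\sigma')=\pi$, their sum is non-positive with two zeros, hence zero, which contradicts non-degeneracy. So the two geodesics exist. By concavity $q_{i,u}$ vanishes at $y$ and $y'$, so it stays in the Euclidean space $\{e_y,e_{y'}\}^\perp$. Hence $Q(\Delta q_i)\leq D^2$, and equality holds by Proposition~\ref{horizon}.

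So $N_1(\sigma)\mapsto N_2(\sigma)$ extends from $F_Y$ to a linear isometry of $Y^\perp$ onto a spacelike subspace of $V$. The orthogonal of this subspace defines a round $m$-sphere, which contains $f(\partial_\infty Y)$ and hence equals it. The stabilizer of $Y$ acts cocompactly on the convex hulls of both spheres. If $m\geq2$, Mostow's rigidity theorem shows that $f|_{\partial_\infty Y}$ is a M\"obius map. If $m=1$, it is a homeomorphism between circles, so its graph is a rectifiable curve. In both cases, at almost every point of the graph for the $m$-dimensional Hausdorff measure,
\begin{equation}\label{ratio}
\frac{|f(\xi')-f(\xi)|}{|\xi'-\xi|}\quad\text{has a limit in $[0,\infty]$ as $\xi'\to\xi$ in $\partial_\infty Y$.}
\end{equation}

The configurations of type $0$ with $\sigma$ interior to $F_Y$, $\zeta_1\in\partial_\infty Y$ and $s_1,s_2>0$ form an $n$-manifold. On it $p_1$ is continuous and injective, hence open, and the corresponding fibres of $\pi_1$ are singletons. So these configurations parametrize an open subset of $\cK$. There \eqref{lower} reads
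$$|\Delta p_i|^2=D^2+s_is_i'|\Delta\zeta_i|^2 .$$
A point at which \eqref{ratio} holds is therefore contracting. The other points form a $\mu$-null set, since $(p_1,p_2)$ is a smooth function of $(\sigma,t,\zeta_1,\zeta_2)$. There are countably many $Y$, and the other index is symmetric.
\end{proof}

\begin{lemm}\label{lusin}
The graph of $f$ is $\mu$-null, and so is the set of points of type $0$ with $s_1s_2=0$. If $X_1,X_2\subset\R^n$ are Lebesgue null, the points of type $0$ in $X_1\times X_2$ form a $\mu$-null set.
\end{lemm}

\begin{proof}
Describe a configuration of type $0$ by the Euclidean coordinates $(\zeta_1,\zeta_2,\nu_1,\nu_2,t)$, where $p_i=\zeta_i+t\nu_i$. It suffices to prove the statements about type $0$ for $\mu$ in these coordinates. Let $\cG_\epsilon$ be the compact set defined by
$$\epsilon\leq t\leq\min_iR_i(\sigma)-\epsilon,\qquad|\zeta_1|\leq1/\epsilon .$$
On $\cG_\epsilon$ the $s_i$ are bounded below. By \eqref{lower}, $(\zeta_i,\nu_i,t)$ is a Lipschitz function of $p_i$. By \eqref{lip}, the distance in $\cG_\epsilon$ is at most a constant times $|\Delta p_1|+|\Delta\zeta_2|$. The same holds with the indices exchanged.

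By quasisymmetry there is $H\geq1$ such that, for every $\xi\in\Lambda_1\cap\R^n$ and $r>0$,
$$f(B(\xi,r)\cap\Lambda_1)\subset B(f(\xi),Hr)\qquad\text{or}\qquad f^{-1}(B(f(\xi),r))\subset B(\xi,r).$$
So there are constants $c,L>0$, depending on $\epsilon$, with the following property. If the first inclusion holds at $\zeta_1$, then $|\Delta p_1|<cr$ implies that the distance in $\cG_\epsilon$ is less than $Lr$. If the second holds, then $|\Delta p_2|<cr$ implies the same.

Let $E\subset\cG_\epsilon$ be compact. A maximal $Lr$-separated subset of $E$ splits into two parts, the $i$-th of which is $cr$-separated in the coordinate $p_i$. We count each part by the volume of a neighbourhood of $p_i(E)$ and let $r\to0$. This gives
$$\mu(E)\leq L_\epsilon\big(\vol p_1(E)+\vol p_2(E)\big).$$
So $\mu(\cG_\epsilon)<\infty$, and by inner regularity the last assertion holds in $\cG_\epsilon$. The same count applies to the graph of $f$, which is therefore null.

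Finally, consider the set where $t=\min_iR_i(\sigma)\geq4\epsilon$ and $|\zeta_1|\leq1/\epsilon$. It is Borel, as $\min_iR_i(\sigma)$ is upper semicontinuous in our coordinates. Its translates by $t\mapsto t-u$, for $u\in[\epsilon,2\epsilon]$, are disjoint isometric subsets of $\cG_\epsilon$. So it is null.
\end{proof}

Proposition~\ref{contract} and Lemmas~\ref{dichotomy}, \ref{ridge} and \ref{lusin} together give:

\begin{cor}\label{ae}
For $\mu$, almost every point of $\cK$ is contracting.\fin
\end{cor}

\textit{Proof of Theorem \ref{main}.}
We derive a contradiction from the assumption that $\rho_1$ and $\rho_2$ are not conjugate.

By Proposition~\ref{cycle} and the Vietoris--Begle theorem, both projections induce isomorphisms $H^n_c(\R^n;\mathbb Z)\to H^n_c(\cK;\mathbb Z)$ in \v{C}ech cohomology. We orient $\cK$ by $\pi_1$. Continuous maps $\cK\to\R^n$ then have local degrees, which are additive and invariant under homotopy. The degree of $\pi_1$ is $1$, and that of $\pi_2$ is some $\varepsilon=\pm1$.

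Let $G$ be the component of $O(n)$ of determinant $(-1)^n\varepsilon$. For $\Theta\in G$ the map $-\Theta\pi_2$ has degree $1$. Put
$$\Psi_\Theta=\pi_1-\Theta\pi_2:\cK\to\R^n .$$
Since $|p_2|=o(|p_1|)$ at infinity, $\Psi_\Theta$ is properly homotopic to $\pi_1$, so it has degree $1$.

\smallskip
\emph{Almost every value of $\Psi_\Theta$ has exactly one preimage.}
A $1$-contracting point is isolated in its $\pi_1$-fibre. This fibre is connected, so it is a singleton. Consider the maximum and the minimum, over the fibres of $\pi_1$, of each coordinate of $p_2$. At the projection of a $1$-contracting point these two functions agree and are pointwise Lipschitz. By Stepanov's theorem they are differentiable at almost all such projections, necessarily with the same differential. Pointwise Lipschitz maps send null sets to null sets. So at $\mu$-almost every $1$-contracting point
$$\Delta p_2=A\,\Delta p_1+o(|\Delta p_1|),\qquad\|A\|\leq1 .$$
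Likewise $\Delta p_1=A\,\Delta p_2+o(|\Delta p_2|)$, with $\|A\|\leq1$, at almost every $2$-contracting point. Call the points of these two kinds \emph{regular}. By Corollary~\ref{ae} they have full measure in $\cK$.

At a regular point of the first kind, the differential of $\Psi_\Theta$ is $I-\Theta A$ in the coordinate $p_1$. At one of the second kind, it is $I-A\Theta^{-1}$ in the coordinate $-\Theta p_2$. Both coordinates have degree $1$, and $\det(I-M)\geq0$ whenever $\|M\|\leq1$. So the local degree of $\Psi_\Theta$ is $+1$ wherever the differential is invertible. The non-regular points, and the regular points with singular differential, have a Lebesgue null image. As the total degree is $1$, the claim follows for every $\Theta\in G$.

\smallskip
\emph{For some $\Theta$, an open set of values has two preimages.}
Since $\kappa<1$, there is $r>0$ such that $|p_2|>2r$ whenever $|p_1|=r$. For $|b|<r$, the homotopy $\lambda(p_1-b)-\Theta p_2$, $\lambda\in[0,1]$, does not vanish on $\{|p_1|=r\}$. As $\pi_2^{-1}(0)=\{(0,0)\}$, the degree of $\Psi_\Theta$ at $b$ on $\{|p_1|<r\}$ is $1$. So every $b$ with $|b|<r$ has a preimage in $\{|p_1|<r\}$.

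The subset $\{|p_1|\geq r\}$ of $\cK$ is connected, because $n\geq2$ and $\pi_1$ is proper with connected fibres. On it $|p_2|-|p_1|$ changes sign. Hence the open set
$$\big\{\,|p_1|>r,\ \big||p_1|-|p_2|\big|<r\,\big\}$$
is not empty. One of the two fibres through any of its points is a singleton, so one of its projections has non-empty interior. It therefore has positive measure and contains a regular point $z$. The set of $\Theta\in G$ with $|\Psi_\Theta(z)|<r$ is open, and it is not empty because $G$ is transitive on spheres.

Write the matrix $A$ of $z$ as $US$, with $U$ orthogonal and $S$ symmetric and non-negative. If $A$ is invertible, both fibres through $z$ are singletons, and comparing the degrees of $\pi_1$ and $\pi_2$ gives $\det U=\varepsilon$. If $A$ is singular, we can choose $U$ with $\det U=\varepsilon$. The differential of $\Psi_\Theta$ at $z$ is then invertible for $\Theta=-U^{-1}\in G$ if $z$ is of the first kind, and for $\Theta=-U\in G$ if it is of the second. Its determinant is analytic on the connected manifold $G$, so it is non-zero on a dense subset.

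We can therefore choose $\Theta\in G$ such that $|\Psi_\Theta(z)|<r$ and the differential at $z$ is invertible. Every $b$ close to $\Psi_\Theta(z)$ has one preimage close to $z$ and another in $\{|p_1|<r\}$. This contradicts the first claim.\fin

\begin{thebibliography}{99}

\bibitem{Bel1} M. Belraouti, Sur la g\'eom\'etrie de la singularit\'e initiale des espaces-temps plats globalement hyperboliques, arXiv:1201.3716.

\bibitem{Bel2} M. Belraouti, Asymptotic behavior of Cauchy hypersurfaces in constant curvature space-times, arXiv:1503.06343.

\bibitem{BG} R. Benedetti and E. Guadagnini, Cosmological time in $(2+1)$-gravity, \emph{Nuclear Phys. B} 613 (2001).

\bibitem{BO} F. Bonahon and J.-P. Otal, Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension 3, \emph{Ann. of Math.} 160 (2004).

\bibitem{BKM} M. Bonk, B. Kleiner and S. Merenkov, Rigidity of Schottky sets, \emph{Amer. J. Math.} 131 (2009).

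\bibitem{Bonsante} F. Bonsante, Flat spacetimes with compact hyperbolic Cauchy surfaces, \emph{J. Differential Geom.} 69 (2005).

\bibitem{CD} R. Charney and M. Davis, The polar dual of a convex polyhedral set in hyperbolic space, \emph{Michigan Math. J.} 42 (1995).

\bibitem{Dular} B. Dular, Bending parameterization of geometrically finite hyperbolic manifolds, arXiv:2609.29450.

\bibitem{DS1} B. Dular and J.-M. Schlenker, Convex co-compact hyperbolic manifolds are determined by their pleating lamination, arXiv:2403.10090.

\bibitem{DS2} B. Dular and J.-M. Schlenker, Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core, arXiv:2612.00396.

\bibitem{HS} Z.-X. He and O. Schramm, Fixed points, Koebe uniformization and circle packings, \emph{Ann. of Math.} 137 (1993).

\bibitem{JM} D. Johnson and J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in \emph{Discrete groups in geometry and analysis}, Birkh\"auser, 1987.

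\bibitem{Kim} I. Kim, Marked length rigidity of rank one symmetric spaces and their product, \emph{Topology} 40 (2001).

\bibitem{LO} M. Lee and H. Oh, Properness and finiteness of totally geodesic submanifolds in the convex core, arXiv:2511.09377.

\bibitem{Mess} G. Mess, Lorentz spacetimes of constant curvature, \emph{Geom. Dedicata} 126 (2007).

\bibitem{Mish} A. Mishchenko, \emph{Rigidity of thin disk configurations}, Ph.D. thesis, University of Michigan, 2012.

\bibitem{Pog} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.

\bibitem{PSS} R. Prosanov, J.-M. Schlenker and G. A. Smith, On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary, arXiv:2610.05506.

\bibitem{RH} I. Rivin and C. Hodgson, A characterization of compact convex polyhedra in hyperbolic 3-space, \emph{Invent. Math.} 111 (1993).

\bibitem{Scannell} K. Scannell, Flat conformal structures and the classification of de Sitter manifolds, \emph{Comm. Anal. Geom.} 7 (1999).

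\bibitem{Tukia1} P. Tukia, The Hausdorff dimension of the limit set of a geometrically finite Kleinian group, \emph{Acta Math.} 152 (1984).

\bibitem{Tukia2} P. Tukia, On isomorphisms of geometrically finite M\"obius groups, \emph{Publ. Math. IH\'ES} 61 (1985).

\end{thebibliography}

\end{document}
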